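\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\B}{\mathcal B}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title[Harmonic map heat flow with weak noise]{Harmonic Map Heat Flow with Arbitrarily Weak Noise: Global Well-posedness and Asymptotic Extinction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The known ways of preventing blow-up in nonlinear parabolic equations by noise use a noise that is superlinear in the solution or very strong. We show that neither is needed for the harmonic map heat flow from a closed surface. We consider a non-degenerate Stratonovich noise, which may be smooth in space and of arbitrarily small amplitude. For every closed target we prove that, almost surely, blow-up in finite time produces a stable harmonic two-sphere. If the target contains no such sphere, the solution starting from any $C^1$ map is therefore global with probability one. This covers the spheres $S^n$, $n\ge3$, and the compact non-abelian Lie groups, for which the deterministic flow is known to blow up. If the noise decays in time, the solution approaches a stable harmonic map along a sequence of times, and for $S^n$ its gradient tends to zero almost surely. The target $S^2$ remains open.

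\bigskip
\noindent\textbf{Keywords}: Stochastic PDEs; Regularization by noise; Harmonic map heat flow; Well-posedness; Feller property.\\
\textbf{Mathematics Subject Classification (2020)}: 60H15, 60H50, 35B44, 58E20
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is concerned with the prevention of blow-up by noise in nonlinear parabolic equations. Our starting point is the work of Hong, Li and Liu \cite{HLL}, whose setting we recall first. On a Gelfand triple $\mathbb V\subset\mathbb H\subset\mathbb V^*$ they consider
\[
dX_t=\mathcal A(X_t)\,dt+\B(X_t)\,dW_t,
\]
where the drift obeys the generalized coercivity condition of Liu and R\"ockner \cite{LR13},
\begin{equation}\label{coer}
2\langle\mathcal A(u),u\rangle+\delta\|u\|_{\mathbb V}^\alpha\le\Phi(\|u\|_{\mathbb H}^2)+C.
\end{equation}
For superlinear $\Phi$, this controls the deterministic equation only for a short time. Equations of this kind include
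\begin{itemize}
\item the \textbf{3D Navier--Stokes equations}, the \textbf{surface growth model} and the \textbf{$p$-Laplace equation with a heat source}, all treated in \cite{HLL};
\item the \textbf{harmonic map heat flow} from a surface, with $\mathbb V=H^3$ and $\mathbb H=H^2$. For maps into the unit sphere $S^n$ it reads
\begin{equation}\label{hmf}
\partial_tu=\Delta u+|\nabla u|^2u,\qquad |u|=1.
\end{equation}
\end{itemize}
It is proved in \cite{HLL} that solutions are global if the noise is large enough to absorb $\Phi$. This forces $\B$ to grow superlinearly.

Behind such results lies the question whether the noise that a physical system actually experiences has the same effect. Thermal noise is weak, has bounded coefficients, and is adjusted neither to the nonlinearity nor to the initial datum. \emph{Can such a noise remove, with probability one, singularities that really occur in the deterministic equation?} We show that it can.

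\subsection{Well-posedness}

Earlier results on the prevention of blow-up fall mainly into three groups.
\begin{enumerate}[(i)]
\item \textbf{Superlinear noise} gives global solutions almost surely, by dominating the nonlinearity. Besides \cite{HLL}, see \cite{BMX,Bag,BZZ} for coefficients depending on a norm of the solution and \cite{Sal,CZ} for pointwise coefficients.
\item \textbf{Strong linear noise} gives global solutions with high probability, with an intensity that depends on the size of the datum. See \cite{GHV,BK} for It\^o noise and \cite{FL,ABL} for transport noise. Agresti \cite{Agr} recently reached the 3D Navier--Stokes equations with transport noise.
\item \textbf{Arbitrarily weak noise} is known to prevent singularities almost surely in finite-dimensional systems \cite{FGP,HM} and in linear equations with rough coefficients \cite{FF}. For nonlinear PDEs it may instead provoke blow-up \cite{dBD,Ho2}.
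\end{enumerate}
A further possibility is to put the noise in the principal part of the equation, as in \cite{DT}.

The flow \eqref{hmf} goes back to Eells and Sampson \cite{ES}. On a surface, Struwe \cite{Str} showed that singularities form by the bubbling of harmonic two-spheres. Chang, Ding and Ye \cite{CDY} showed that this happens in finite time for smooth maps into $S^2$, hence into every $S^n$ with $n\ge2$. For the stochastic flow into $S^2$, Hocquet constructed solutions with bubbling \cite{Ho1} and proved that a degenerate noise respecting corotational symmetry leads to blow-up with positive probability \cite{Ho2}. Particular blow-up solutions appear to be unstable once the symmetry is dropped; see \cite{BW,DPW} and, for Schr\"odinger maps, \cite{MRR}. This has suggested that a non-degenerate noise might prevent blow-up, a possibility discussed in \cite{Ho2}.

Let $\Sigma$ be a closed surface, $N\subset\R^m$ a closed submanifold, and $P(y)$ the orthogonal projection onto $T_yN$. The Langevin equation for the Dirichlet energy is obtained by adding noise to the heat equation and projecting onto the constraint:
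\begin{equation}\label{lang}
du=P(u)\Delta u\,dt+\varepsilon P(u)\circ dW.
\end{equation}
Here $W$ is $(1-\Delta)^{-s}$ applied to a cylindrical Wiener process. Our first result is a special case of Theorems \ref{th1} and \ref{th2}.

\begin{theorem}\label{intro1}
Let $\varepsilon>0$, $s\ge5$ and $u_0\in C^1(\Sigma;N)$ be arbitrary.
\begin{enumerate}[(i)]
\item Almost surely, if the solution of \eqref{lang} blows up in finite time, then one of its bubbles is a stable harmonic sphere.
\item If there is no nonconstant stable harmonic map $S^2\to N$, then \eqref{lang} has a unique global classical solution with probability one, and its Markov semigroup is Feller. This holds for $N=S^n$, $n\ge3$, and for all compact Lie groups with a bi-invariant metric.
\end{enumerate}
\end{theorem}

Some comments are in order.
\begin{itemize}
\item To our knowledge, this is the first nonlinear parabolic equation whose smooth solutions are known to blow up and in which a bounded noise of arbitrarily small amplitude is shown to prevent blow-up almost surely, for every initial datum.
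\item The noise does not damp the solution, and it becomes negligible at the scale of a singularity. Its role is to trigger an instability.
\item No symmetry, smallness or description of the blow-up is assumed. Bubbles may be degenerate, may form towers, and may concentrate at any rate.
\item The target $S^2$ is \emph{not} covered by (ii), since all its harmonic spheres are stable. The proof also uses the gradient structure and the scale invariance of the energy, so it says nothing about the Navier--Stokes equations.
\end{itemize}

\subsection{Asymptotic extinction}

A second theme of \cite{HLL} is that noise can turn blow-up into extinction. A non-degenerate noise of constant intensity keeps exciting the solution, so we let its amplitude decay. We obtain the following asymptotic counterpart (see Theorem \ref{th3}).

\begin{theorem}\label{intro2}
In Theorem \ref{intro1}(ii), replace $\varepsilon$ by $\varepsilon(1+t)^{-\gamma}$ with $\gamma>1/2$. Almost surely, $u$ is global and converges in $C^1$, along a sequence of times tending to infinity, to a stable harmonic map homotopic to $u_0$. If $N=S^n$, $n\ge3$, then $\|\nabla u(t)\|_\infty\to0$ almost surely.
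\end{theorem}

This is a stochastic version of the Eells--Sampson theorem. The hypothesis of nonpositive curvature is replaced by the absence of stable harmonic spheres.

\subsection{Proof strategy}

The total dissipation $\int\!\!\int|P(u)\Delta u|^2$ is finite and invariant under parabolic scaling. We show that blow-up through unstable bubbles would use an infinite amount of it.

Consider the first time at which $\|\nabla u\|_\infty=2^j$, and rescale so that this gradient becomes $1$. If no stable bubble arises, the Jacobi operator of the rescaled map $U$ has a positive eigenvalue of order one. A small Cameron--Martin shift of the noise excites the corresponding eigenfunction. The shifted and unshifted solutions have almost the same law. They also separate exponentially for as long as both stay close to $U$. Hence, with probability at least $1/3$, the solution moves a fixed distance away from $U$ within a rescaled time of order $j\log j$. By the Cauchy--Schwarz inequality this costs a dissipation of at least $c/(j\log j)$, and the sum over $j$ diverges.

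In finite dimensions, the avoidance of unstable equilibria by noisy dynamics is a classical theme \cite{Pem}. The comparison of two coupled trajectories near a saddle, and the principle that a trajectory which moves must lose energy, are used in optimization by Jin et al.\ \cite{Jin}. The idea that only stable singularities should survive perturbation is that of Colding and Minicozzi \cite{CM} for mean curvature flow. Here the saddles appear only in a singular limit, in which the noise vanishes. The main work is to obtain an escape estimate that is uniform in the scale and cheap enough to be summed over all scales.

\subsection{Structure of the paper}

Section \ref{sec:main} states the assumptions and the main results, and Section \ref{sec:ex} applies them to concrete targets. The proofs are in Section \ref{sec:proof}, and standard tools are collected in the Appendix. Unless stated otherwise, $C$ denotes a constant that depends only on $\Sigma$, $N$ and the coefficients of the equation.

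\section{Main results}\label{sec:main}

Let $(\Sigma,g)$ be a closed connected smooth Riemannian surface, and let $N\subset\R^m$ be a closed smooth submanifold. By Nash's theorem, every closed Riemannian manifold is of this form. Let $\Pi$ be the nearest point projection onto $N$, defined on a tubular neighborhood. For $y\in N$, the matrix $P(y)=D\Pi(y)$ is the orthogonal projection onto $T_yN$. On tangent vectors, $A(y)=D^2\Pi(y)$ is the second fundamental form, which takes normal values. For $U:\Sigma\to N$ put
\[
E(U)=\frac12\int_\Sigma|\nabla U|^2,\qquad\tau(U)=P(U)\Delta U=\Delta U-A(U)(\nabla U,\nabla U).
\]
A \emph{tangent field} along $U\in C^1(\Sigma;N)$ is a map $z\in H^1(\Sigma;\R^m)$ with $P(U)z=z$. For tangent fields we set
\[
Q_U(z,\xi)=\int_\Sigma\nabla z\cdot\nabla\xi-A(U)(\nabla U,\nabla U)\cdot A(U)(z,\xi).
\]

\begin{definition}
A map $U$ is \emph{harmonic} if $\tau(U)=0$. In that case $Q_U$ is the second variation of $E$, and $U$ is \emph{stable} if $Q_U(z,z)\ge0$ for all tangent fields $z$. A \emph{stable harmonic sphere} is a nonconstant stable harmonic map $S^2\to N$. We also regard it as a map on $\R^2$, by stereographic projection.
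\end{definition}

\subsection{Well-posedness and Feller property}

Let $(e_k)$ be an orthonormal basis of $L^2(\Sigma)$ with $-\Delta e_k=\mu_ke_k$. Let $(\beta_k)$ be independent standard $\R^d$-valued Brownian motions for a filtration $(\mathscr F_t)$ satisfying the usual conditions, and put
\[
W(t,x)=\sum_kq_ke_k(x)\beta_k(t),\qquad a(t)=(1+t)^{-\gamma},\quad\gamma\ge0.
\]
We study
\begin{equation}\label{spde}
du=\big[\tau(u)+a(t)^2F(x,u)\big]dt+a(t)\B(u)\circ dW,\qquad u(0)=u_0.
\end{equation}
The main case is the autonomous one, $\gamma=0$. The term $F$ allows for anisotropies and external fields. With
\[
\kappa(x)=\log(16+x)\,\log\log(16+x),\qquad x\ge0,
\]
our assumptions are the following.

\begin{enumerate}
\item[$(\mathbf{A_1})$] (Coefficients) $F:\Sigma\times N\to\R^m$ and $\B:N\to L(\R^d,\R^m)$ are smooth, $F(x,y)\in T_yN$, and the range of $\B(y)$ is $T_yN$.
\item[$(\mathbf{A_2})$] (Regularity) $\sum_kq_k^2(1+\mu_k)^8<\infty$.
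\item[$(\mathbf{A_3})$] (Non-degeneracy) There are $c_0,r>0$ such that $q_k\ge c_0e^{-r\kappa(\mu_k)}$ for all $k$.
\item[$(\mathbf{A_4})$] (Instability) $N$ contains no stable harmonic sphere.
\end{enumerate}

\begin{remark}
Conditions $(\mathbf{A_2})$ and $(\mathbf{A_3})$ are unchanged if all $q_k$ are multiplied by $\varepsilon>0$. By Weyl's law they hold for $q_k=\varepsilon(1+\mu_k)^{-s}$, $s\ge5$. They also hold for $q_k=\varepsilon e^{-\kappa(\mu_k)}$, in which case $W$ is $C^\infty$ in space.
\end{remark}

\begin{definition}
A \emph{local solution} of \eqref{spde} is a pair $(u,\zeta)$, where $\zeta>0$ is a stopping time and $u$ is an adapted process with paths in
\[
C([0,\zeta);C^1(\Sigma;N))\cap L^1_{\rm loc}([0,\zeta);C^2)\cap L^2_{\rm loc}([0,\zeta);H^2),
\]
such that \eqref{spde} holds on $[0,\zeta)$ for every $x\in\Sigma$. It is \emph{maximal} if $\sup_{t<\zeta}\|\nabla u(t)\|_\infty=\infty$ on $\{\zeta<\infty\}$, and \emph{global} if $\zeta=\infty$ almost surely.
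\end{definition}

A unique maximal solution exists for every $u_0\in C^1(\Sigma;N)$, by Lemma \ref{local}. Our first theorem holds for every target.

\begin{theorem}\label{th1}
Suppose that $(\mathbf{A_1})$--$(\mathbf{A_3})$ hold, and let $u_0\in C^1(\Sigma;N)$. Almost surely on $\{\zeta<\infty\}$, there are times $t_j\uparrow\zeta$, points $x_j\in\Sigma$ and a stable harmonic sphere $\omega$ such that $\lambda_j=\|\nabla u(t_j)\|_\infty^{-1}\to0$ and
\[
u\big(t_j,\exp_{x_j}(\lambda_j\,\cdot)\big)\to\omega\quad\text{in }C^1_{\rm loc}(\R^2).
\]
\end{theorem}

\begin{theorem}\label{th2}
Suppose that $(\mathbf{A_1})$--$(\mathbf{A_4})$ hold. For every $u_0\in C^1(\Sigma;N)$, equation \eqref{spde} has a unique global solution, and
\begin{equation}\label{moment}
\EE\Big[E(u(t))+\int_0^t\|\tau(u)\|_{L^2}^2\,ds\Big]\le e^{Ct}\big(1+E(u_0)\big).
\end{equation}
If $\sum_kq_k^2\mu_k^n<\infty$ for all $n$, then $u(t)\in C^\infty$ for all $t>0$. If $u_0^n\to u_0$ in $C^1(\Sigma;N)$, the corresponding solutions converge almost surely in $C([0,T];C^1)$, for every $T$. For $\gamma=0$ the solutions form a time-homogeneous Markov process on $C^1(\Sigma;N)$ with the Feller property.
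\end{theorem}

\begin{remark}
Some non-degeneracy is necessary. Let $N=S^n$, $F=0$ and $\B(y)\Omega=\Omega y$ for $\Omega\in\mathfrak{so}(n+1)$, and let only the constant mode be forced. Then $u$ is a random rigid rotation of the deterministic solution, so it blows up whenever the latter does.
\end{remark}

\subsection{Asymptotic extinction}

\begin{theorem}\label{th3}
Suppose that $(\mathbf{A_1})$--$(\mathbf{A_4})$ hold and $\gamma>1/2$. Let $u_0\in C^1(\Sigma;N)$. Almost surely, there are times $t_i\to\infty$ and a stable harmonic map $u_\infty:\Sigma\to N$, homotopic to $u_0$, such that
\[
u(t_i)\to u_\infty\ \text{ in }C^1,\qquad\lim_{t\to\infty}E(u(t))=E(u_\infty).
\]
If all stable harmonic maps $\Sigma\to N$ are constant, then $\|\nabla u(t)\|_\infty\to0$ almost surely.
\end{theorem}

\section{Examples/Applications}\label{sec:ex}

In each example it suffices to check $(\mathbf{A_4})$. The instability results that we use are classical.

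\subsection{Spheres and their quotients}

Let $N=S^n$. Then $Q_U(z,z)=\int|\nabla z|^2-|\nabla U|^2|z|^2$. Following Leung \cite{Leu}, let $z_1,\dots,z_{n+1}$ be the columns of $P(U)=I-U\otimes U$. Since $\sum_i|\nabla z_i|^2=2|\nabla U|^2$ and $\sum_i|z_i|^2=n$,
\[
\sum_iQ_U(z_i,z_i)=(2-n)\int|\nabla U|^2.
\]
For $n\ge3$, every stable harmonic map from a closed surface is therefore constant. This gives the following result.

\begin{theorem}
Let $n\ge3$ and assume $(\mathbf{A_1})$--$(\mathbf{A_3})$. For every $u_0\in C^1(\Sigma;S^n)$, the equation
\[
du=(\Delta u+|\nabla u|^2u)\,dt+a(t)\B(u)\circ dW
\]
has a unique global solution. If $\gamma>1/2$, then $\|\nabla u(t)\|_\infty\to0$ almost surely.
\end{theorem}

Without noise, and for $\Sigma=S^2$, the solutions of \cite{CDY} with values in an equatorial $S^2\subset S^n$ blow up.

Maps from $S^2$ lift to covering spaces, so $(\mathbf{A_4})$ also holds for all spherical space forms of dimension at least three. These include $SO(3)$ and the order parameter space $S^3/Q_8$ of biaxial nematics, with their round metrics. Taking $N=S^4$ and $F$ the negative gradient of the bulk potential, Theorem \ref{th2} covers the Landau--de Gennes flow of $Q$-tensors of unit norm.

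\subsection{Compact Lie groups}

Let $N=G$ carry a bi-invariant metric, let $\omega:S^2\to G$ be harmonic and nonconstant, and put $\alpha=\omega^{-1}d\omega$. We use the associated family of flat connections \cite{Uhl},
\[
\alpha_\theta=\frac{1+\cos\theta}2\,\alpha+\frac{\sin\theta}2\,{*\alpha}.
\]
Flatness follows from $d\alpha=-\frac12[\alpha\wedge\alpha]$, $d{*\alpha}=0$, $[{*\alpha}\wedge{*\alpha}]=[\alpha\wedge\alpha]$ and $[\alpha\wedge{*\alpha}]=0$. As $S^2$ is simply connected, $\alpha_\theta=\omega_\theta^{-1}d\omega_\theta$ for a smooth family of maps with $\omega_0=\omega$. We have $E(\omega_\theta)=\frac12(1+\cos\theta)E(\omega)$, so $\omega$ is unstable and $(\mathbf{A_4})$ holds. If $G$ is connected and non-abelian, it contains a totally geodesic round $S^3$ or $SO(3)$, so the deterministic flow again has solutions that blow up.

\subsection{Positive isotropic curvature}

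Let $N$ have dimension $n\ge4$ and positive curvature on totally isotropic two-planes, as is the case under strict quarter pinching. Micallef and Moore \cite{MM} proved that every nonconstant harmonic map $S^2\to N$ has Morse index at least $(n-3)/2$. Hence $(\mathbf{A_4})$ holds. The condition is also preserved under Riemannian products, since the components of a stable harmonic map are stable.

\section{Proof of main results}\label{sec:proof}

Subsection \ref{s1} contains the local theory and the energy estimate. Subsection \ref{s2} studies the Jacobi operator, with constants that are uniform in the scale. The escape estimate is proved in Subsection \ref{s3}, and Subsection \ref{s4} identifies the limits of rescaled solutions. The theorems are deduced in Subsections \ref{s5} and \ref{s6}. Throughout, we assume $(\mathbf{A_1})$--$(\mathbf{A_3})$.

\subsection{Local solutions and energy estimates}\label{s1}

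We remove the stochastic integral by the transformation of Doss and Sussmann \cite{Dos,Sus}. Extend $F$, $\B$ and $A$ smoothly to all $y\in\R^m$, with compact support. For $t\ge t_0$, let $Y=Y_{t_0,t}(x,y)$ solve
\[
dY=a^2F(x,Y)\,dt+a\,\B(Y)\circ dW(t,x),\qquad Y_{t_0,t_0}(x,y)=y.
\]
By $(\mathbf{A_2})$ and the Sobolev embedding, $\sum_kq_k^2\|e_k\|_{C^6}^2<\infty$. In the clock $\int_{t_0}^ta^2$ the equation is autonomous, so Lemma \ref{kunita} applies on $\Sigma\times\R^m$. Thus the maps $Y_{t_0,t}(x,\cdot)$ are diffeomorphisms of $\R^m$. They preserve $N$, because the vector fields are tangent to it. With norms taken jointly in $(x,y)$, we have:
\begin{enumerate}
\item[(F1)] $Y_{t_0,t}$ and its inverse are continuous in $t$ for the $C^4$ topology. If $\int_0^\infty a^2<\infty$, both converge in $C^4$ as $t\to\infty$.
\item[(F2)] For each $\epsilon>0$ there is $b>0$ such that $\int_{t_0}^{t_1}a^2\le b$ implies
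\[
\PP\Big(\sup_{t_0\le t\le t_1}\|Y_{t_0,t}-\id\|_{C^3}\le\epsilon\Big)\ge\frac{19}{20}.
\]
\end{enumerate}
Write $u(t,x)=Y_{t_0,t}(x,v(t,x))$. By the generalized It\^o formula \cite[Theorem 3.3.2]{Kun}, applied to $Y$ and to its inverse, $u$ solves \eqref{spde} if and only if
\begin{equation}\label{veq}
\partial_tv=(D_yY)^{-1}\tau(u).
\end{equation}
Expanding $\tau(u)$ by the chain rule turns this into
\begin{equation}\label{veq2}
\partial_tv=\tau(v)+R(t,x,v,\nabla v),\qquad R(t,x,y,p)=R_2(p,p)+R_1p+R_0.
\end{equation}
The tensors $R_i(t,x,y)$ are smooth functions of $(x,y)$ and of the derivatives of $Y$ up to order two, and they vanish for $Y=\id$. They are therefore continuous in $t$ with values in $C^2$, and
\begin{equation}\label{Rsmall}
\sum_i\|R_i(t)\|_{C^1}\le C\|Y_{t_0,t}-\id\|_{C^3}\quad\text{whenever }\|Y_{t_0,t}-\id\|_{C^3}\le\tfrac12.
\end{equation}
Comparing \eqref{veq} with \eqref{veq2} shows that $R(t,x,y,p)\in T_yN$ when $y\in N$ and $p$ takes values in $T_yN$.

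\begin{lemma}\label{local}
For every initial time $t_0\ge0$ and every datum in $C^1(\Sigma;N)$, there is a unique maximal solution $(u,\zeta)$. It has the following properties.
\begin{enumerate}[(i)]
\item Pathwise, if $T<\zeta$, then solutions with data close enough in $C^1$ exist on $[t_0,T]$ and depend continuously on the datum in $C([t_0,T];C^1)$.
\item If $\theta$ is a stopping time, then on $\{\theta<\zeta\}$ the conditional law of $(u(t))_{t\ge\theta}$ given $\mathscr F_\theta$ is that of the solution started from $u(\theta)$ at time $\theta$.
\item If $\sum_kq_k^2\mu_k^n<\infty$ for all $n$, then $u(t)\in C^\infty$ for $t_0<t<\zeta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a realization of $Y$. For maps with values near $N$, consider
\[
\partial_tv=\Delta v-D^2\Pi(v)(\nabla v,\nabla v)+R\big(t,x,\Pi(v),D\Pi(v)\nabla v\big).
\]
This is a semilinear heat equation whose nonlinearity is continuous in $t$ and $C^2$ in the other variables. The usual contraction argument in $C([t_0,T];C^1)$ \cite[Chapter 15, \S1]{Tay} gives a unique local solution, which depends continuously on the datum. It can be continued as long as $\nabla v$ stays bounded and $v$ stays near $N$. Parabolic smoothing gives, locally in time, $\|v(t)\|_{C^2}=O((t-t_0)^{-1/2})$ and $v\in L^2_tH^2_x$. If $Y$ is smooth in $(x,y)$, a bootstrap gives $v(t)\in C^\infty$ for $t>t_0$.

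The vector $f=v-\Pi(v)$ is normal to $N$ at $\Pi(v)$, whereas
\[
(\partial_t-\Delta)f=R-D\Pi(v)(\partial_t-\Delta)v
\]
is tangent there. Hence $\int|f|^2$ is nonincreasing and $f=0$. So $v$ takes values in $N$ and solves \eqref{veq2}.

By construction, the solution is adapted and is a measurable function of $t_0$, the datum and the increments of $W$ after $t_0$. Together with uniqueness and the strong Markov property of $W$, this gives (ii).
\end{proof}

For the solution started at time $0$, put
\[
\Omega_0=\Big\{\int_0^\zeta a^2\,dt<\infty\Big\}.
\]
This event contains $\{\zeta<\infty\}$, and it is the whole probability space if $\gamma>1/2$.

\begin{lemma}\label{energy}
Almost surely on $\Omega_0$, the energy $E(u(t))$ has a finite limit as $t\uparrow\zeta$, and
\[
\int_0^\zeta\|\tau(u)\|_{L^2}^2\,dt<\infty.
\]
If the solution is global, then \eqref{moment} holds.
\end{lemma}

\begin{proof}
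In It\^o form the drift is $\tau(u)+a^2\tilde F(x,u)$ with $\tilde F\in C^1$. Apply It\^o's formula in the triple $H^2\subset H^1\subset L^2$ \cite[Theorem 4.2.5]{LR15}, after localization. Since $\langle\Delta u,\tau(u)\rangle=\|\tau(u)\|_{L^2}^2$, we get
\[
dE(u)=-\|\tau(u)\|_{L^2}^2dt+a^2\Big(\big\langle\nabla u,\nabla[\tilde F(\cdot,u)]\big\rangle+\frac12\sum_kq_k^2\big\|\nabla[e_k\B(u)]\big\|_{L^2}^2\Big)dt+dM,
\]
with a local martingale $M$. The bracket is at most $C(1+E(u))$. With $\Gamma_t=\exp(-C\int_0^ta^2)$, the process
\[
\Gamma_t\big(1+E(u(t))\big)+\int_0^t\Gamma_s\|\tau(u)\|_{L^2}^2\,ds
\]
is therefore a nonnegative local supermartingale on $[0,\zeta)$. It has a finite limit at $\zeta$, and $\Gamma_\zeta>0$ on $\Omega_0$. This proves the first assertion, and Fatou's lemma gives the second.
\end{proof}

\subsection{Rescaling and the Jacobi operator}\label{s2}

For $\lambda\in(0,1]$, let $\Sigma_\lambda=(\Sigma,\lambda^{-2}g)$, and rescale time by $\lambda^{-2}$. Since $\Sigma$ is two-dimensional, both $E$ and $\int\|\tau(u)\|_{L^2}^2dt$ are unchanged. Equations \eqref{veq} and \eqref{veq2} keep their form, with $R_1,R_0$ replaced by $\lambda R_1,\lambda^2R_0$. In terms of the original metric we define
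\[
\|f\|_{C^1_\lambda}=\|f\|_\infty+\lambda\|\nabla f\|_\infty,\qquad\|f\|_{C^{3/2}_\lambda}=\|f\|_\infty+\lambda^{3/2}\|f\|_{C^{1,1/2}(\Sigma)}.
\]
The symbol $\|\nabla f\|_\infty$ always refers to the original metric. When we work on $\Sigma_\lambda$, all other quantities refer to the rescaled metric, and $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm and scalar product of $L^2(\Sigma_\lambda)$.

Let $U\in C^1(\Sigma;N)$ satisfy $|\nabla U|\le1$ on $\Sigma_\lambda$. There is $C_0=C_0(N)$ such that
\[
|A(U)(\nabla U,\nabla U)\cdot A(U)(z,z)|\le C_0|\nabla U|^2|z|^2.
\]
Consequently,
\begin{equation}\label{form}
\|z\|_{H^1}^2\le Q_U(z,z)+(C_0+1)\|z\|^2\le(2C_0+1)\|z\|_{H^1}^2.
\end{equation}
The form $-Q_U$ thus defines a self-adjoint operator with compact resolvent, the Jacobi operator. Let $C_0\ge\nu_1\ge\nu_2\ge\cdots$ be its eigenvalues, and write $\nu(\lambda,U)=\nu_1$.

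\begin{lemma}\label{gap}
For each $K\ge1$ there is $c_K>0$ with the following property. Let $\lambda\in(0,1]$, $|\nabla U|\le1$ on $\Sigma_\lambda$ and $E(U)\le K$. Then there is $\alpha\in(\frac1{2K},\frac1K)$, not an eigenvalue, such that for all tangent fields $z$,
\[
-Q_U(z,\bar z)\ge\alpha\langle z,\bar z\rangle+c_K\|z\|_{H^1}^2,\qquad\|\bar z\|_{H^1}\le C\|z\|_{H^1}.
\]
Here $\bar z=z_+-z_-$, and $z_+$ and $z_-$ are the spectral components of $z$ above and below $\alpha$.
\end{lemma}

\begin{proof}
We first bound the dimension of the span $Z$ of the eigenfunctions with $\nu_i\ge1/(2K)$. Put $V=|\nabla U|^2$, so that $V\le1$ and $\int V\le2K$. Every $z\in Z$ satisfies
\begin{equation}\label{Z}
\|\nabla z\|^2+\frac1{2K}\|z\|^2\le C_0\int V|z|^2.
\end{equation}
Cover $\Sigma_\lambda$ by balls of a small radius $\varrho$, with overlap bounded independently of $\varrho$ and $\lambda$. Call a ball $B$ heavy if $\int_BV>\varrho^2|B|$. There are at most $CK\varrho^{-4}$ heavy balls. Let $z_B$ be the mean of $z$ over $B$. If $z_B=0$ for every heavy ball, Poincar\'e's inequality gives
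\[
\int V|z|^2\le2\sum_B\Big(\int_B|z-z_B|^2+|z_B|^2\int_BV\Big)\le C\varrho^2\|z\|_{H^1}^2.
\]
For $\varrho=\varrho(K)$ small, this is compatible with \eqref{Z} only if $z=0$. Hence $\dim Z\le n_K:=CmK\varrho^{-4}$.

It follows that some $\alpha\in(\frac1{2K},\frac1K)$ is at distance at least $1/(4K(n_K+1))$ from the spectrum. Then $|\nu_i-\alpha|\ge c_K(C_0+1-\nu_i)$ for all $i$. If $z_i$ are the coordinates of $z$ in an orthonormal eigenbasis, then
\[
-Q_U(z,\bar z)-\alpha\langle z,\bar z\rangle=\sum_i|\nu_i-\alpha|z_i^2\ge c_K\sum_i(C_0+1-\nu_i)z_i^2.
\]
The last sum is the middle term of \eqref{form}, and it has the same value for $z$ and $\bar z$. Both assertions follow.
\end{proof}

The next lemma shows that the Jacobi operator of $U$ governs the difference of any two maps that are $C^1$-close to $U$. The map $U$ need not be harmonic.

\begin{lemma}\label{lin}
Let $|\nabla U|\le1$ on $\Sigma_\lambda$. Let $v,v'\in C^1(\Sigma;N)\cap H^2$ be within distance $2\eta$ of $U$ in $C^1_\lambda$, where $\eta$ is smaller than a constant depending only on $N$. Put $w=v'-v$ and $z=P(U)w$. Then $\|w-z\|_{H^1}\le C\eta\|z\|_{H^1}$, and for every tangent field $\xi$ along $U$,
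\[
\big|\langle\tau(v')-\tau(v),\xi\rangle+Q_U(z,\xi)\big|\le C\eta\|z\|_{H^1}\|\xi\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Since $w=\Pi(v')-\Pi(v)$,
\[
w-z=\Big(\int_0^1\big[D\Pi(v+\theta w)-D\Pi(U)\big]d\theta\Big)w.
\]
The matrix in parentheses has $C^1_\lambda$ norm at most $C\eta$. This gives $|w-z|\le C\eta|w|$ and the first assertion.

Write $\mathcal N(v)=A(v)(\nabla v,\nabla v)$, which is normal to $N$ at $v$. As $\xi=P(U)\xi$,
\[
(\mathcal N(v')-\mathcal N(v))\cdot\xi=(\mathcal N(v')-\mathcal N(v))\cdot(P(U)-P(v))\xi-\mathcal N(v')\cdot(P(v')-P(v))\xi.
\]
The first term on the right is at most $C\eta(|w|+|\nabla w|)|\xi|$ in absolute value. In the second, $\mathcal N(v')=\mathcal N(U)+O(\eta)$ and
\[
(P(v')-P(v))\xi=\int_0^1D^2\Pi(v+\theta w)(w,\xi)\,d\theta=A(U)(z,\xi)+O(\eta|w||\xi|).
\]
Therefore
\[
\langle\tau(v')-\tau(v),\xi\rangle=-\int\nabla w\cdot\nabla\xi+\int\mathcal N(U)\cdot A(U)(z,\xi)+O\big(\eta\|w\|_{H^1}\|\xi\|\big).
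\]
It remains to replace $w$ by $z$, using the first assertion.
\end{proof}

\subsection{Escape from unstable states}\label{s3}

For $K\ge1$ and $\lambda\in(0,1]$, we call $U$ \emph{$K$-unstable at scale $\lambda$} if
\[
\lambda\|\nabla U\|_\infty\le1,\qquad\|U\|_{C^{3/2}_\lambda}\le K,\qquad E(U)\le K,\qquad\nu(\lambda,U)\ge1/K.
\]
The following estimate is the core of the paper. The parameter $\ell$ in it is the amplitude of the noise after rescaling.

\begin{proposition}\label{escape}
For each $K\ge1$ there are $\Lambda\ge1$ and $c,\ell_0\in(0,1)$ with the following property. Let $t_0\ge0$ and $\lambda\in(0,1]$ satisfy $\ell:=\lambda a(t_0)\le\ell_0$. Let $u$ start at time $t_0$ from a map $U$ that is $K$-unstable at scale $\lambda$, and put
\begin{equation}\label{rho}
\rho=\inf\{t\ge t_0:\lambda\|\nabla u(t)\|_\infty\ge2\}\wedge\big(t_0+\Lambda\lambda^2\kappa(1/\ell)\big).
\end{equation}
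Then
\[
\PP\Big(\int_{t_0}^\rho\|\tau(u)\|_{L^2}^2\,dt\ge\frac c{\kappa(1/\ell)}\Big)\ge\frac13.
\]
\end{proposition}

\begin{proof}
We work on $\Sigma_\lambda$, with time $s=(t-t_0)/\lambda^2$, and put $L=\Lambda\kappa(1/\ell)$. The constants are chosen in the order $\eta\in(0,\frac14)$, $\epsilon$, $\Lambda$, $\ell_0$, and all depend only on $K$. The constants $C$ do not depend on them.

\smallskip
\noindent\textbf{Step 1: the noise is small.}
Define
\[
\sigma=\inf\{s\ge0:\|u(s)-U\|_{C^1_\lambda}\ge\eta\},\qquad\mathcal G=\Big\{\sup_{t_0\le t\le t_0+\lambda^2L}\|Y_{t_0,t}-\id\|_{C^3}\le\epsilon\Big\}.
\]
Up to time $\sigma$ we have $|\nabla u|\le1+\eta<2$, so the solution cannot blow up before $\sigma$. Since $\int_{t_0}^{t_0+\lambda^2L}a^2\le\Lambda\ell^2\kappa(1/\ell)$, property (F2) gives $\PP(\mathcal G)\ge19/20$ if $\ell_0$ is small.

Let $v$ be as in \eqref{veq}, so that $v(0)=U$. On $\Sigma_\lambda$ we have $\nabla u=D_yY\,\nabla v+\lambda\nabla_xY$. Using also \eqref{Rsmall}, we choose $\epsilon$ so small that on $\mathcal G$, for $s\le\sigma\wedge L$,
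\begin{equation}\label{close}
\|u-v\|_{C^1_\lambda}\le\eta/2,\qquad|(D_yY)^{-1}-I|\le\eta,
\end{equation}
and so that the rescaled $R$ is bounded by $\eta$ and $\eta$-Lipschitz in $(y,p)$ for $|p|\le2$.

\smallskip
\noindent\textbf{Step 2: a shift of the noise.}
Let $\varphi$ be an eigenfunction for $\nu=\nu(\lambda,U)\in[1/K,C_0]$, with $\|\varphi\|=1$. By \eqref{form}, $\|\varphi\|_{H^1}\le C$. By $(\mathbf{A_1})$ the matrix $\B(y)$ has constant rank, so its Moore--Penrose inverse $\B(y)^+$ is smooth on $N$. The field $\psi=\B(U)^+\varphi$ satisfies $\B(U)\psi=\varphi$ and $\|\psi\|_{H^1}\le C$. Let $\chi$ be the projection of $\psi$ onto the modes $e_k$ with $\lambda^2\mu_k\le\eta^{-2}$. Then
\begin{equation}\label{chi}
\|\chi\|\le C,\qquad\|\B(U)\chi-\varphi\|\le C\eta.
\end{equation}
In the original variables, put
\[
W'(t)=W(t)+\int_0^th,\qquad h(t,x)=\delta\lambda^{-2}a(t)^{-1}\chi(x)\mathbf 1_{[t_0,t_0+\lambda^2]}(t).
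\]
We have $\|\chi\|_{L^2(\Sigma)}\le C\lambda$, and $a(t)\ge2^{-\gamma}\ell$ on the support of $h$. By $(\mathbf{A_3})$, the squared Cameron--Martin norm of the shift is
\[
\int\sum_kq_k^{-2}\big|\langle h(t),e_k\rangle_{L^2(\Sigma)}\big|^2dt\le C\delta^2\ell^{-2}e^{2r\kappa(\eta^{-2}\lambda^{-2})}\le\delta^2e^{2C_\eta\kappa(1/\ell)},
\]
where we used $\ell\le\lambda$. Choose
\[
\delta=\tfrac1{10}e^{-C_\eta\kappa(1/\ell)}.
\]
Let $u'$ be the solution driven by $W'$ and started from $U$ at time $t_0$. It exists because $W'$ has the law of $W$ under an equivalent measure. Define $\sigma'$ as $\sigma$, with $u'$ in place of $u$. By Lemma \ref{prob}(i),
\begin{equation}\label{tv}
\PP(\sigma'>L)\ge\PP(\sigma>L)-\tfrac1{20}.
\end{equation}
Write $u'=Y(x,v')$ with the \emph{same} flow $Y$ as before. In the rescaled variables, $v'$ solves \eqref{veq2} with the additional term
\[
\delta\mathbf 1_{\{s\le1\}}(D_yY)^{-1}\B(u')\chi.
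\]
The bounds \eqref{close} hold for $u',v'$ on $\mathcal G$ up to time $\sigma'\wedge L$.

\smallskip
\noindent\textbf{Step 3: the two solutions separate.}
We show that, up to a null set,
\begin{equation}\label{empty}
\mathcal G\cap\{\sigma>L\}\cap\{\sigma'>L\}=\emptyset.
\end{equation}
On this event, $v$ and $v'$ stay within $2\eta$ of $U$ in $C^1_\lambda$ for $s\le L$. Put $z=P(U)(v'-v)$. Then $z(0)=0$ and $\partial_sz\in L^2_sL^2_x$. By Lemma \ref{lin}, Step 1 and \eqref{chi}, for almost every $s\le L$ and all tangent fields $\xi$,
\begin{equation}\label{zeq}
\Big|\langle\partial_sz,\xi\rangle+Q_U(z,\xi)-\delta\mathbf 1_{\{s\le1\}}\langle\varphi,\xi\rangle\Big|\le C\eta\big(\|z\|_{H^1}+\delta\mathbf 1_{\{s\le1\}}\big)\|\xi\|_{H^1}.
\end{equation}

For $s\le1$, the field $z^0(s)=\delta\nu^{-1}(e^{\nu s}-1)\varphi$ makes the left side of \eqref{zeq} vanish, and $\|z^0\|_{H^1}\le C\delta$. Take $\xi=z-z^0$. For small $\eta$, \eqref{form} gives
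\begin{align*}
\frac12\frac d{ds}\|\xi\|^2&\le-\|\xi\|_{H^1}^2+(C_0+1)\|\xi\|^2+C\eta(\|\xi\|_{H^1}+\delta)\|\xi\|_{H^1}\\
&\le(C_0+1)\|\xi\|^2+C\eta^2\delta^2.
\end{align*}
Hence $\|z(1)-z^0(1)\|\le C\eta\delta$.

Take $\alpha$ from Lemma \ref{gap} and put $G=\langle z,\bar z\rangle=\|z_+\|^2-\|z_-\|^2$. Since $\nu>\alpha$ and $\|z^0(1)\|\ge\delta$, we have, for small $\eta$,
\[
G(1)\ge\delta^2\big((1-C\eta)^2-(C\eta)^2\big)\ge\delta^2/2.
\]
For $s\ge1$, take $\xi=\bar z$ in \eqref{zeq}. Lemma \ref{gap} yields
\[
\tfrac12G'=\langle\partial_sz,\bar z\rangle\ge\alpha G+(c_K-C\eta)\|z\|_{H^1}^2.
\]
We now fix $\eta$ so small that the preceding requirements hold and $C\eta\le c_K$. As $2\alpha\ge1/K$,
\[
G(L)\ge\tfrac12\delta^2e^{(L-1)/K}\ge\tfrac1{200e}\exp\big((\Lambda/K-2C_\eta)\kappa(1/\ell)\big).
\]
On the other hand $|z|\le1$, so $G(L)\le|\Sigma|\lambda^{-2}\le|\Sigma|e^{2\kappa(1/\ell)}$. For large $\Lambda$ the two bounds are incompatible. This proves \eqref{empty}.

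\smallskip
\noindent\textbf{Step 4: motion costs dissipation.}
By \eqref{empty}, $\PP(\sigma>L)+\PP(\sigma'>L)\le1+\frac1{20}$. Together with \eqref{tv} this gives $\PP(\sigma>L)\le\frac{11}{20}$. Thus
\[
\PP(\mathcal G\cap\{\sigma\le L\})\ge\tfrac8{20}>\tfrac13.
\]
On this event, $t_0+\lambda^2\sigma\le\rho$, and $\|v(\sigma)-U\|_{C^1_\lambda}\ge\eta/2$ by \eqref{close}. Moreover $|\partial_sv-\Delta v|\le C$ on $[0,\sigma]$, so Lemma \ref{parab}(i) gives $\|v(\sigma)-U\|_{C^{3/2}_\lambda}\le CK$. By Lemma \ref{parab}(ii), $\|v(\sigma)-U\|\ge c'$ for some $c'=c'(K)\in(0,1)$. Finally, \eqref{veq} and \eqref{close} imply $|\partial_sv|\le2|\tau(u)|$. Hence
\[
c'\le2\int_0^\sigma\|\tau(u)\|\,ds\le2\sqrt L\Big(\int_0^\sigma\|\tau(u)\|^2ds\Big)^{1/2}.
\]
The last integral is scale invariant, so the proposition holds with $c=(c')^2/(4\Lambda)$.
\end{proof}

We return to the solution started at time $0$, and sum the estimate over disjoint time intervals.

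\begin{corollary}\label{sum}
Fix $K\ge1$. Let $(\theta_j)$ be nondecreasing stopping times, let $\lambda_j\in(0,1]$ be $\mathscr F_{\theta_j}$-measurable, and put $\ell_j=\lambda_ja(\theta_j)$. Let $B_j\in\mathscr F_{\theta_j}$ be events on which
\begin{itemize}
\item $\theta_j<\zeta$, $\ell_j\le\ell_0$, and $u(\theta_j)$ is $K$-unstable at scale $\lambda_j$;
\item the time $\rho_j$ given by \eqref{rho} for $(\theta_j,\lambda_j)$ satisfies $\rho_j\le\theta_{j+1}$.
\end{itemize}
Then $\sum_j\mathbf 1_{B_j}/\kappa(1/\ell_j)<\infty$ almost surely on $\Omega_0$.
\end{corollary}

\begin{proof}
The variable $X_j=\mathbf 1_{B_j}\min\{1,\int_{\theta_j}^{\rho_j}\|\tau(u)\|_{L^2}^2dt\}$ is $\mathscr F_{\theta_{j+1}}$-measurable. By Lemma \ref{local}(ii) and Proposition \ref{escape},
\[
\EE[X_j\mid\mathscr F_{\theta_j}]\ge\frac{c\,\mathbf 1_{B_j}}{3\kappa(1/\ell_j)}.
\]
By Lemma \ref{energy}, $\sum_jX_j<\infty$ almost surely on $\Omega_0$. Now apply Lemma \ref{prob}(ii).
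\end{proof}

\subsection{Passage to the limit}\label{s4}

Call $(t,\lambda)$ \emph{admissible} if $\lambda\in(0,1]$, $\lambda^2/2\le t<\zeta$, and $\lambda\|\nabla u\|_\infty$ is at most $2$ on $[t-\lambda^2/2,t]$ and at most $1$ at time $t$.

\begin{lemma}\label{limit}
Almost surely on $\Omega_0$, the following hold.
\begin{enumerate}[(i)]
\item There is a random $K<\infty$ such that $E(u(t))\le K$ and $\|u(t)\|_{C^{3/2}_\lambda}\le K$ for all admissible pairs.
\item Let $(t_j,\lambda_j)$ be admissible, with $t_j-\lambda_j^2\to\zeta$ and $\limsup_j\nu(\lambda_j,u(t_j))\le0$.
\begin{enumerate}[(a)]
\item If $\lambda_j\to0$ and $\lambda_j\|\nabla u(t_j)\|_\infty=1$, there are points $x_j$ such that a subsequence of $u(t_j,\exp_{x_j}(\lambda_j\,\cdot))$ converges in $C^1_{\rm loc}(\R^2)$ to a stable harmonic sphere.
\item If $\inf_j\lambda_j>0$, a subsequence of $u(t_j)$ converges in $C^1$ to a stable harmonic map $\Sigma\to N$.
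\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
The argument is pathwise, and the constants may be random. Use \eqref{veq} with $t_0=0$. By (F1), $Y_{0,t}$ and its inverse converge in $C^4$ as $t\uparrow\zeta$.

(i) For an admissible pair, $|\nabla v|$ and $|\partial_sv-\Delta v|$ are uniformly bounded on $\Sigma_\lambda$ during the time interval $[t-\lambda^2/2,t]$. By Lemma \ref{parab}(i), $v$ is uniformly bounded in $C^{3/2}_\lambda$ on $[t-\lambda^2/4,t]$, and hence so is $u$. The energy is bounded by Lemma \ref{energy}.

(ii) The dissipation on $[t_j-\lambda_j^2/4,t_j]$ tends to zero, by Lemma \ref{energy}. So this interval contains a time $t_j'$ at which $\|\tau(u(t_j'))\|\to0$, the norm being taken on $\Sigma_{\lambda_j}$. By \eqref{veq}, also $\|v(t_j)-v(t_j')\|\to0$. This convergence is uniform, by Lemma \ref{parab}(ii). Since $t_j$ and $t_j'$ both tend to $\zeta$, it follows that $u(t_j)-u(t_j')\to0$ uniformly.

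In case (a), let $x_j$ be a maximum point of $|\nabla u(t_j)|$. In normal coordinates at $x_j$, the metric of $\Sigma_{\lambda_j}$ converges smoothly on compact sets to the Euclidean one. By the bounds from (i), a subsequence of $u(t_j)$ and $u(t_j')$ converges in $C^1_{\rm loc}$ to a common limit $\omega:\R^2\to N$. It satisfies $|\nabla\omega(0)|=1$, has finite energy, and is weakly harmonic. By Lemma \ref{su}, it extends to a smooth harmonic map on $S^2$.

For $\xi\in C_c^\infty(\R^2;\R^m)$, put $z_j=P(u(t_j))\xi$. Then
\[
Q_{u(t_j)}(z_j,z_j)\ge-\nu(\lambda_j,u(t_j))\|z_j\|^2.
\]
Letting $j\to\infty$ gives $Q_\omega(P(\omega)\xi,P(\omega)\xi)\ge0$. The form $Q_\omega$ is conformally invariant, and smooth functions vanishing near a given point are dense in $H^1(S^2)$. Hence $\omega$ is stable.

Case (b) follows from the same argument on $\Sigma$ itself.
\end{proof}

\subsection{Proof of global well-posedness and Feller property}\label{s5}

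For integers $j\ge2$ with $2^j>\|\nabla u_0\|_\infty$, set
\begin{equation}\label{theta}
\theta_j=\inf\{t<\zeta:\|\nabla u(t)\|_\infty\ge2^j\},\qquad\lambda_j=2^{-j},\qquad\ell_j=2^{-j}a(\theta_j),
\end{equation}
with $\inf\emptyset=\infty$. For these times, \eqref{rho} gives $\rho_j\le\theta_{j+1}$. If all $\theta_j$ are finite, then $\theta_j\uparrow\zeta$, and $(\theta_j,\lambda_j)$ is admissible for large $j$.

Apply Corollary \ref{sum} for every integer $K$, with $B_j$ the event described in its first item, and use Lemma \ref{limit}(i). We obtain that, almost surely on $\Omega_0\cap\{\theta_j<\infty\text{ for all }j\}$,
\begin{equation}\label{alt}
\liminf_{j\to\infty}\nu(\lambda_j,u(\theta_j))>0\quad\Longrightarrow\quad\sum_j\frac1{\kappa(1/\ell_j)}<\infty.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th1}]
The event $\{\zeta<\infty\}$ is contained in $\Omega_0$, and on it all $\theta_j$ are finite. Moreover $1/\ell_j\le2^j(1+\zeta)^\gamma$, so $\kappa(1/\ell_j)=O(j\log j)$ and the series in \eqref{alt} diverges. Hence $\liminf_j\nu(\lambda_j,u(\theta_j))\le0$ almost surely on $\{\zeta<\infty\}$. Lemma \ref{limit}(ii)(a), applied to a subsequence, gives the stable harmonic sphere.
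\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
By Theorem \ref{th1} and $(\mathbf{A_4})$, $\zeta=\infty$ almost surely. Estimate \eqref{moment} is contained in Lemma \ref{energy}. Uniqueness, smoothness, the Markov property and the almost sure continuous dependence on the datum follow from Lemma \ref{local}. If $f$ is bounded and continuous on $C^1(\Sigma;N)$, dominated convergence then shows that $u_0\mapsto\EE f(u(t))$ is continuous. This is the Feller property.
\end{proof}

\subsection{Proof of asymptotic extinction}\label{s6}

\begin{proof}[Proof of Theorem \ref{th3}]
Here $\Omega_0$ is the whole probability space, and $\zeta=\infty$ almost surely.

\smallskip
\noindent\textbf{Step 1.} We show that almost surely, for all large $i$,
\begin{equation}\label{growth}
\sup_{t\le i^3+1}\|\nabla u(t)\|_\infty\le2^i.
\end{equation}
If this fails, then $\theta_i\le i^3+1$ for infinitely many $i$, with $\theta_i$ as in \eqref{theta}. In particular, all $\theta_j$ are finite. By Lemma \ref{limit}(ii)(a) and $(\mathbf{A_4})$, the hypothesis of \eqref{alt} holds. For such an $i$ and $\log i\le j\le i$, we have $1/\ell_j\le2^j(i^3+2)^\gamma\le C^j$. Therefore
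\[
\sum_j\frac1{\kappa(1/\ell_j)}\ge\frac1C\sum_{\log i\le j\le i}\frac1{j\log j}.
\]
The right side tends to infinity with $i$. By \eqref{alt}, this happens only on a null set.

\smallskip
\noindent\textbf{Step 2.} Define
\[
\tilde\theta_i=\inf\big\{t>i^3:(t-i^3)^{1/2}\|\nabla u(t)\|_\infty\ge1\big\}\wedge(i^3+1),\qquad\tilde\lambda_i=(\tilde\theta_i-i^3)^{1/2}.
\]
The pairs $(\tilde\theta_i,\tilde\lambda_i)$ are admissible. Either $\tilde\lambda_i=1$ or $\tilde\lambda_i\|\nabla u(\tilde\theta_i)\|_\infty=1$. By \eqref{growth}, $\tilde\lambda_i\ge2^{-i}$ for all large $i$. Put $\tilde\ell_i=\tilde\lambda_ia(\tilde\theta_i)$, so that $\tilde\ell_i\le i^{-3\gamma}\to0$.

Fix an integer $K$. Let $B_i$ be the event that $\tilde\lambda_i\ge2^{-i}$ and $u(\tilde\theta_i)$ is $K$-unstable at scale $\tilde\lambda_i$. On $B_i$ we have $\kappa(1/\tilde\ell_i)\le Ci\log i$. For $i\ge i_0(K)$, the time given by \eqref{rho} is then at most
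\[
i^3+1+C\Lambda i\log i\le(i+1)^3\le\tilde\theta_{i+1}.
\]
Corollary \ref{sum} gives $\sum_i\mathbf 1_{B_i}/(i\log i)<\infty$, so $B_i$ fails for infinitely many $i$. This holds for every $K$. By Lemma \ref{limit}(i), we conclude that almost surely
\[
\liminf_{i\to\infty}\nu(\tilde\lambda_i,u(\tilde\theta_i))\le0.
\]
Pass to a subsequence realizing this lower limit. By Lemma \ref{limit}(ii)(a) and $(\mathbf{A_4})$, the scales $\tilde\lambda_i$ are bounded below along it. Lemma \ref{limit}(ii)(b) now gives times $t_i\to\infty$ and a stable harmonic map $u_\infty=\lim u(t_i)$. It is homotopic to $u_0$, because $u$ is a continuous path and uniformly close maps into $N$ are homotopic. The energy converges by Lemma \ref{energy}, and its limit must be $E(u_\infty)$.

\smallskip
\noindent\textbf{Step 3.} Suppose that all stable harmonic maps $\Sigma\to N$ are constant. Then $E(u(t))\to0$. By the H\"older bound of Lemma \ref{limit}(i), an admissible pair with $\lambda\|\nabla u(t)\|_\infty\ge\epsilon$ satisfies $E(u(t))\ge c(\epsilon,K)>0$. Applied to $(\theta_j,\lambda_j)$, this shows that $\theta_j=\infty$ for some $j$. Then $(t,2^{-j})$ is admissible for all $t\ge1$, and the same observation gives $\|\nabla u(t)\|_\infty\to0$.
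\end{proof}

\section{Appendix}

\begin{lemma}[{\cite[Sections 4.6 and 4.8]{Kun}}]\label{kunita}
Let $V_0,V_1,\dots$ be vector fields on a smooth manifold, supported in a common compact set. Suppose that $\sum_k\|V_k\|_{C^{n+2}}^2<\infty$ for some $n\ge1$. Then the equation
\[
dY=V_0(Y)dt+\sum_{k\ge1}V_k(Y)\circ d\beta_k,
\]
driven by independent real Brownian motions, generates a stochastic flow of $C^n$ diffeomorphisms. Almost surely, the flow and its inverse are continuous in time for the $C^n$ topology.
\end{lemma}

\begin{lemma}\label{parab}
The following hold on $\Sigma_\lambda$, with constants independent of $\lambda\in(0,1]$.
\begin{enumerate}[(i)]
\item If $|v|+|\partial_sv-\Delta v|\le M$ on $[0,S]$, then $\|v(s)\|_{C^{3/2}_\lambda}\le CM$ for $\frac14\le s\le S$, and $\|v(s)\|_{C^{3/2}_\lambda}\le C(M+\|v(0)\|_{C^{3/2}_\lambda})$ for $0\le s\le S$.
\item If $\|f\|_{C^{3/2}_\lambda}\le M$ and $\|f\|_{C^1_\lambda}\ge\eta$, then $\|f\|_{L^2(\Sigma_\lambda)}\ge c(M,\eta)>0$.
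\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma$, for $0<t\le1$, the heat semigroup is uniformly bounded on $C^{1,1/2}$ and maps $L^\infty$ to $C^{1,1/2}$ with norm at most $Ct^{-3/4}$; see \cite[Chapter 15, \S1]{Tay}. With $t=\lambda^2s$, the same bounds hold on $\Sigma_\lambda$ for the norm $C^{3/2}_\lambda$. Duhamel's formula on $[(s-\frac14)_+,s]$ gives (i). In (ii), the gradient of $f$ on $\Sigma_\lambda$ is bounded and $\frac12$-H\"older, with constant $CM$. By Taylor's formula, $|f|$ is bounded below on some ball, with radius and lower bound depending only on $M$ and $\eta$.
\end{proof}

\begin{lemma}[{\cite[Theorem 3.6]{SU}}]\label{su}
A smooth harmonic map $\R^2\to N$ of finite energy extends to a smooth harmonic map $S^2\to N$. By elliptic regularity, this applies to $C^1$ weakly harmonic maps.
\end{lemma}

\begin{lemma}\label{prob}
\begin{enumerate}[(i)]
\item If $W'-W$ is deterministic and has Cameron--Martin norm $H$, then $|\PP(W'\in B)-\PP(W\in B)|\le H/2$ for all measurable sets $B$.
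\item Let $(\mathscr G_j)$ be a filtration, and let $X_j\in[0,1]$ be $\mathscr G_{j+1}$-measurable. Then $\sum_j\EE[X_j\mid\mathscr G_j]<\infty$ almost surely on $\{\sum_jX_j<\infty\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cameron--Martin theorem, the relative entropy of the two laws in (i) is $H^2/2$, and Pinsker's inequality gives the claim. For (ii), the inequality $e^{-x}\le1-x/2$ on $[0,1]$ shows that $\exp\sum_{j\le n}\big(\frac12\EE[X_j\mid\mathscr G_j]-X_j\big)$ is a positive supermartingale. It is therefore almost surely bounded.
\end{proof}

\end{document}
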